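# Packing Stability And Convexity In Dimension Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body in $\mathbb R^4$ can be fully packed by $k$ equal symplectic balls for all large $k$, and that the error term in the Weyl law for its ECH capacities is bounded. No regularity of the boundary is assumed. Both results also hold for star-shaped domains with $C^{1,1}$ boundary. By an example of Edtmair, this is the exact threshold for packing stability of star-shaped domains on the Hölder scale. The proof applies, at every scale, the Laplacian estimate that Chaidez and Edtmair used to bound the Ruelle invariant.

## 1. Introduction

In [Bi], Biran discovered that volume is the only obstruction to packing a closed rational symplectic 4-manifold by many equal balls. Let $p_k(X)$ be the supremum of the proportion of the volume of $X$ that can be covered by $k$ disjoint, equal, symplectically embedded balls. We say that $X$ has *packing stability*, or is *stable*, if $p_k(X)=1$ for all large $k$.

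The problem of deciding which manifolds are stable was raised in [Bi] and is Problem 4 in [CHLS]. All closed 4-manifolds are stable [BHO], but Cristofaro-Gardiner–Hind [CH] found bounded open subsets of $\mathbb R^4$ that are not. Their obstruction is the error term in the Weyl law for the ECH capacities [H1],
$$e_k(X):=c_k(X)-2\sqrt{k\operatorname{vol}(X)}.$$
The best general results for domains are due to Edtmair.

**Theorem 1.1** [E1, Theorems A, D, C].

(a) *Every compact connected symplectic 4-manifold with smooth boundary is stable.*

(b) *If $X\subset\mathbb R^4$ is a compact domain with smooth boundary, then $e_k(X)=O(1)$.*

(c) *There are unstable star-shaped domains, arbitrarily $C^1$-close to the ball, whose boundary is $C^{1,\alpha}$ for every $\alpha<1$.*

Edtmair leaves open what happens for $C^2$ boundary, and does not expect his techniques to reach that threshold [E1, §1.3]. In this paper, we settle this question for star-shaped domains. We also settle the stability problem for all convex bodies, whose boundaries need not be $C^1$.

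### 1.1. Packing Stability Of Convex Bodies

A *star-shaped domain* is a set $X=\{H_X\le1\}\subset\mathbb R^4$, where $H_X$ is continuous, 2-homogeneous and positive away from $0$. We call $X$ *smooth* if $H_X$ is smooth away from $0$, and *semiconvex* if $H_X+C|z|^2$ is convex for some $C$.

**Theorem 1.2.** *Every semiconvex star-shaped domain in $\mathbb R^4$ is stable. In particular, every convex body and every star-shaped domain with $H_X\in C^{1,1}$ is stable.*

Stability depends only on the interior. Thus the interiors of the domains in Theorem 1.1(c) are not symplectomorphic to the interior of any convex body.

### 1.2. Weyl Law Of Convex Bodies

For a general convex body, the known lower bound on the error term was $e_k\ge-Ck^{1/4}$, proved in [CH] following Hutchings [H2]. Sharper results were known under toric symmetry [CMM]. We obtain the optimal order.

**Theorem 1.3.** *Every semiconvex star-shaped domain $X\subset\mathbb R^4$ satisfies $e_k(X)=O(1)$.*

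### 1.3. Commutators And Convexity

Edtmair cuts a domain into simple pieces by factoring the holonomy of its boundary into commutators. The number of commutators is bounded on a $C^\infty$-neighborhood of the identity [E2]. We need a bound that uses only a one-sided estimate on second derivatives.

Let $B_r\subset\mathbb R^2$ be the closed disk of radius $r$. For a disk $\Delta$, let $G(\Delta)$ be the group of Hamiltonian diffeomorphisms compactly supported in its interior, and let $\operatorname{Cal}(\phi_H)=\iint H$ be the Calabi homomorphism. An element is *$\epsilon$-small* if it is generated in time one by a compactly supported $H$ with $|H|\le\epsilon$.

**Theorem 1.4.** *For each $\Lambda$ there is an $R$ with the following property. Let $H_t\in C_c^\infty(B_1)$ be a Hamiltonian with*
$$D^2H_t\ge-m(t)\,\mathrm{Id},\qquad\int_0^1m(t)\,dt\le\Lambda,\qquad\operatorname{Cal}(\phi_H)=0.$$
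*Then for every $\epsilon>0$, the map $\phi_H$ is a product in $G(B_R)$ of two commutators and an $\epsilon$-small map.*

*Proof Sketch.* Chaidez–Edtmair [CE] observed that the linearized flow of a convex Hamiltonian rotates positively, at a rate bounded by the Laplacian, and that the integral of the Laplacian is controlled by $C^0$ data. They deduced a bound on the Ruelle invariant.

We apply this idea to pairs of trajectories at every distance. Over a time interval of length $1/N$, the Laplacian bound makes the flow Lipschitz-close to the identity off a set of area $O(1/N)$. Positivity of rotation then shows that, off a set of area $O(1/N^2)$, the Hessian on this bad set has nearly rank one. A linear symplectic change of coordinates makes such a Hessian small. The problem thus reduces to a smaller copy of itself and to the case of $C^1$-small maps, which we treat by averaging. ∎

**Remark 1.5.** We do not treat general 4-manifolds with $C^{1,1}$ boundary, and our stability threshold is not effective.

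### Outline

In **§2**, we define the cost of a disk map and prove a localization lemma. In **§3**, we bound the cost of $C^1$-small maps. In **§4**, we bound the cost of semiconvex flows and prove Theorem 1.4. In **§5**, we prove Theorems 1.2 and 1.3.

Throughout, $|E|$ is area and $\mathcal M$ is the Hardy–Littlewood maximal operator. The Hamiltonian vector field of $H$ on $\mathbb R^2$ is $J\nabla H$, where $J$ is the clockwise quarter turn. We set $|\phi|:=\|D\phi-\mathrm{Id}\|_\infty$. In §§2–4, the constants in $\lesssim$ are absolute unless a subscript is shown.

## 2. Cost Of A Disk Map

In this section, we introduce a version of commutator length that is weighted by area, and we explain how to localize it.

### 2.1. Blocks And Cost

A *block* $[\Delta,\phi]$ is a disk $\Delta$ with an element $\phi\in G(\Delta)$, up to area-preserving diffeomorphism. We work in the free abelian group on blocks. Fix a block $u_0$ on $B_1$ with Calabi invariant $1$, and let $u_j$ be its dilation by $2^j$ for $j\in\mathbb Z$. Then $\operatorname{Cal}(u_j)=16^j$.

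**Definition 2.1.** The *relations* and their *prices* are the following.

- (R1) $[\Delta,\phi_1\cdots\phi_n]-\sum_i[\Delta,\phi_i]$ for $n\ge0$, with price $(n+1)|\Delta|$.
- (R2) $[\Delta,\phi_1\cdots\phi_n]-\sum_i[\Delta_i,\phi_i]$ for disjoint disks $\Delta_i\subset\Delta$, with price $2|\Delta|$.
- (R3) A block $u_j$, with price its area.
- (R4) An $\epsilon$-small block, with price its area.

Let $\kappa_\epsilon(z)\in[0,\infty]$ be the infimal total price of writing $z$ as a signed sum of relations. The *cost* of $z$ is $\kappa(z):=\sup_\epsilon\kappa_\epsilon(z)$.

These functions are symmetric and subadditive. Enlarging the disk of a block costs at most twice the new area, so we often write $[\phi]$. If $z_\ell$ is the dilation of $z$ by a dyadic number $\ell$ (a power of two), then
$$\kappa_\epsilon(z_\ell)=\ell^2\kappa_{\epsilon/\ell^2}(z).\tag{2.1}$$
By Banyaga's theorem [Ba], the kernel of $\operatorname{Cal}$ is the commutator subgroup of $G(\Delta)$. Hence a block with $\operatorname{Cal}\in\mathbb Z[1/2]$ has finite cost. Also, $16u_j-u_{j+1}$ is a signed sum of relations (R1) and (R2) of price $\lesssim4^j$.

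**Proposition 2.2** (Commutators). *There is a constant $C_0$ with the following property. Suppose that $\operatorname{Cal}(\phi)=0$, $|\Delta|\le A$ and $\kappa[\Delta,\phi]<A$. Let $U\supset\Delta$ be a disk of area at least $C_0A$. Then for every $\epsilon>0$, $\phi$ is a product in $G(U)$ of two commutators and an $\epsilon$-small map.*

*Proof.* Write $[\Delta,\phi]$ as a signed sum of relations of price less than $A$, with parameter $\epsilon'\le A$ in (R4).

We first remove the terms $\sum m_ju_j$ of type (R3). The number $\gamma=\sum m_j16^j$ satisfies $|\gamma|\le\epsilon'A$, since (R1) and (R2) have zero Calabi invariant. Say $\gamma\ge0$, and put $q_j=\lfloor\sum_{i\le j}m_i16^{i-j-1}\rfloor$. Then
$$\sum m_ju_j=\sum d_ju_j+\sum q_j(16u_j-u_{j+1}),$$
where the $d_j$ are the base 16 digits of $\gamma$. We have $q_j=0$ when $4^j\ge A$, so $\sum|q_j|4^j\lesssim A$. For small $\epsilon'$, the blocks with $d_j\ne0$ are $\epsilon$-small. We may therefore use only (R1), (R2) and (R4), at a price $\lesssim A$.

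Place the relations in disjoint subdisks of $U$. Let $p\in G(U)$ be the product of all blocks occurring with positive sign, and $n$ the product of those occurring with negative sign. The two sides of (R2) can be placed so that they are the same map.

The two sides of (R1) can be placed so that they differ by a commutator, by the following standard trick (cf. [BIP]). Take disjoint copies of $\Delta$, and let $\sigma$ permute them cyclically, respecting their identifications with $\Delta$. For the appropriate cyclic order, $(\phi_1,\dots,\phi_n)\sigma$ is conjugate to $(\phi_1\cdots\phi_n,1,\dots,1)\sigma$.

A product of commutators in disjoint disks is one commutator. So $pn^{-1}$ is a commutator times an $\epsilon$-small map.

The positive blocks are exactly the negative blocks together with $[\Delta,\phi]$. Any two area-preserving embeddings of a finite disjoint union of disks into $\operatorname{int}U$ differ by an element of $G(U)$. Thus $\phi$ is a conjugate of $n^{-1}$ times a conjugate of $p$. This costs one more commutator. ∎

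### 2.2. Generating Functions

A function $S$ with $\|D^2S\|_\infty\le1$ defines an area-preserving map by
$$T_S\big(z-\tfrac12J\nabla S(z)\big)=z+\tfrac12J\nabla S(z).$$
We call $z$ the *midpoint*. The norm of $DT_S-\mathrm{Id}$ is comparable to that of $D^2S$ at the midpoint. Each $\phi\in G(B_r)$ with $|\phi|\le1/2$ equals $T_S$ for some $S\in C_c^\infty(B_r)$, and $T_S$ is $\|S\|_\infty$-small.

A *chain* in $B_r$ is a finite sequence $S_g\in C_c^\infty(B_r)$ whose *step size* $\max_g\|D^2S_g\|_\infty$ is at most a small absolute constant $c$. Its *product* is $\Phi=T_{S_N}\cdots T_{S_1}$ and its *length* is $\sum_g\|D^2S_g\|_{L^4}$.

### 2.3. Localization

Fix a chain in $B_1$ and a small $\delta>0$. Let $z_g(x)$ be the midpoint of the $g$-th step of the trajectory of $x$. In the spirit of Crippa–De Lellis [CD], put
$$a(x,r):=\sum_g r^{-1}\operatorname{osc}_{B(z_g(x),r)}\nabla S_g.$$
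Call $x$ *good* if $a(x,r)\le\delta$ for all $r$. Let $\Omega$ be the open set of *bad* points. Induction on $g$ gives the following.

$(\ast)$ If $|y-x|=r$ and $a(x,2r)\le\delta$, then the differences of corresponding points, and of corresponding midpoints, on the trajectories of $y$ and $x$ stay within $2\delta r$ of $y-x$.

**Lemma 2.3** (Localization). *Let $\delta$ be smaller than an absolute constant, let $|\Omega|\le1$ and let $\epsilon>0$. Then there are*

- *finitely many non-overlapping dyadic squares $Q_i\subset\Omega$, with sides $\ell_i$ and centers $c_i$,*
- *good points $x_i$ with $|x_i-c_i|\lesssim\ell_i$,*
- *a map $\Phi^0\in G(B_2)$ with $|\Phi^0|\lesssim\delta$,*
- *chains $S^{i,\pm}$ in $B_{32\ell_i}$, with products $\Phi^{i,\pm}$,*

*such that*
$$\kappa_\epsilon\Big([\Phi]-[\Phi^0]-\sum_i\big([\Phi^{i,+}]-[\Phi^{i,-}]\big)\Big)\lesssim1.$$
*For each $g$, the disks of radius $50\ell_i$ about $c_i(g):=c_i+z_g(x_i)-x_i$ have bounded overlap. In the coordinate centered at $c_i(g)$,*
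$$S_g^{i,\pm}=\chi\cdot(S_g-P_{i,g})+R,\qquad|D^k\chi|\lesssim\ell_i^{-k},\qquad|D^kR|\lesssim m_{i,g}\ell_i^{2-k}\quad(k\le3).\tag{2.2}$$
*Here $\chi\ge0$ and $R$ are supported in $B_{30\ell_i}$, and $P_{i,g}$ is the affine Taylor polynomial of $S_g$ at $z_g(x_i)$. The number $m_{i,g}$ is the $g$-th term of $a(x_i,C_1\ell_i)$ for a large absolute $C_1$, so $\sum_gm_{i,g}\le\delta$.*

*The same holds for a Hamiltonian flow $\phi^t$, with $S_g$, $z_g(x)$ and $\sum_g$ replaced by $H_t$, $\phi^t(x)$ and $\int dt$.*

*Proof.* Fix a tiny dyadic $\ell_*$. Tile the plane by the maximal dyadic squares satisfying
$$\ell(Q)\le\max\big(\ell_*,\,10^{-3}\operatorname{dist}(Q,\Omega^c)\big),$$
and let $x_i$ be a good point nearest to $c_i$. Squares whose disks $B(c_i,100\ell_i)$ meet have comparable sizes. We can therefore color the squares with a bounded number of colors, so that these disks are disjoint within each color.

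By $(\ast)$, the disks $B(c_i(g),0.8\ell_i)$ cover the plane. Also by $(\ast)$, if $z_g(y)\in B(c_i(g),50\ell_i)$ then $y\in B(c_i,51\ell_i)$. This gives the bounded overlap. It also gives partitions of unity $\chi_{i,g}$ subordinate to the disks $B(c_i(g),\ell_i)$, with $|D^k\chi_{i,g}|\lesssim\ell_i^{-k}$. Define
$$S_g^b:=\sum_{\operatorname{color}(j)\le b}\chi_{j,g}S_g+\sum_{\operatorname{color}(j)>b}\chi_{j,g}P_{j,g}.$$
These are chains in $B_2$, since $P_{j,g}=0$ when $x_j\notin B_1$. Let $\Phi^b$ be their products. The last one is $\Phi$.

On $B(c_i(g),50\ell_i)$, the function $S_g^b-P_{i,g}$ has the form (2.2), apart from the support condition, with $R=\sum_{\operatorname{color}(j)>b}\chi_{j,g}(P_{j,g}-P_{i,g})$. Its gradient is $\lesssim m_{i,g}\ell_i$.

Subtracting $P_{i,g}$ amounts to passing to the frame that is translated along the trajectory of $x_i$. In this frame, trajectories starting in $B(c_i,40\ell_i)$ move by $\lesssim\delta\ell_i$. For $b=0$ we have $\chi=0$, so $|\Phi^0|\lesssim\delta$.

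It also follows that $(\Phi^{b-1})^{-1}\Phi^b$ is supported in the disks $B(c_i,2\ell_i)$ of color $b$. For such an $i$, take a cutoff supported in $B_{30\ell_i}$ and equal to $1$ on $B_{20\ell_i}$. Multiply $S^b_g-P_{i,g}$ and $S_g^{b-1}-P_{i,g}$ by it to define $S_g^{i,+}$ and $S_g^{i,-}$. Near $c_i$, we then have
$$(\Phi^{b-1})^{-1}\Phi^b=(\Phi^{i,-})^{-1}\Phi^{i,+}.$$
Relations (R1) and (R2) now give the estimate, with the sum taken over all squares near $B_2$. The blocks with $\ell_i=\ell_*$ are $C\delta\ell_*^2$-small, so they can be discarded using (R4). The other squares lie in $\Omega$. The proof for flows is identical. ∎

## 3. Cost Bound For $C^1$-Small Maps

In this section, we prove the following estimate.

**Theorem 3.1.** *There is a $c'>0$ such that $\kappa[B_1,\phi]\lesssim1$ whenever $|\phi|\le c'$.*

### 3.1. Factorization

Cutting off a generating function increases its step size by a constant factor. We undo this with a corona decomposition (cf. [G, Ch. VIII]). Factorizations in a similar spirit, without the area constraint, appear in [DRS].

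**Lemma 3.2** (Factorization). *For each $K\ge1$ there is a dyadic $L=L(K)$ with the following property. Let $S\in C^\infty_c(B_1)$ satisfy $\|D^2S\|_\infty\le K\sigma$, where $K\sigma$ is smaller than an absolute constant. Then $T_S$ is the product of a chain in $B_L$ of step size at most $\sigma$ and length at most $L\|D^2S\|_4$.*

*Proof.* Let $f=D^2S/(K\sigma)$, and write $f_Q$ for its average over a dyadic square $Q$. Fix $\eta\ll1/K$, and integers $k,m$ with $2^{-k},1/m\le\eta$.

**Trees.** The first tree consists of the squares $Q$ with $|f_{Q'}|\le\eta$ for all dyadic $Q'\supset Q$. Inductively, a maximal square $R$ not yet in a tree is a *root*. Its tree consists of the $Q\subset R$ with $|f_{Q'}-f_R|\le\eta$ whenever $Q\subset Q'\subset R$. Orthogonality of martingale differences and the dyadic maximal inequality give, for every dyadic square $P$,
$$\sum_{R\subset P}|R|\lesssim_K|P|\qquad\text{and}\qquad\sum_R|R|\lesssim_K\|f\|_4^4.\tag{3.1}$$

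Call $Q$ *marked* if the dyadic squares of sides $2^{-k}\ell(Q)$ and $2^{1-k}\ell(Q)$ in $201Q$ do not all lie in one tree. In that case, $201Q$ meets the boundary of a root $R$ with $\ell(Q)\le2^k\ell(R)$.

The squares related in this way to a given $R$ have total area $\lesssim_K|R|$. The boundaries of all roots larger than $P$ lie, near $P$, on a bounded number of lines. Hence the marked squares also satisfy (3.1).

Let $B_Q$ be the disk of radius $10\ell(Q)$ about the center $c_Q$ of $Q$. Let $\nu=\sum1_{B_Q}$, summed over marked squares. For $h\ge0$, (3.1) gives
$$\int\nu h\lesssim\sum|Q|\inf_Q\mathcal Mh\lesssim_K\int_{\bigcup Q}\mathcal Mh.$$
By duality, $\|\nu\|_8^8\lesssim_K\|f\|_4^4$.

**Generations.** Fix a tiny $r_*$. Let $\mathcal Q_1$ be the finite set of marked squares of side at least $r_*$. Let $\mathcal Q_{g+1}$ consist of the $Q\in\mathcal Q_1$ with $B_Q\subsetneq B_{Q'}$ for some $Q'\in\mathcal Q_g$. Put
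$$U_g=\bigcup_{Q\in\mathcal Q_g}B_Q,\qquad r_g(x)=\max\Big(r_*,\ \max_{Q\in\mathcal Q_g}\big(10\ell(Q)-|x-c_Q|\big)\Big).$$
The functions $r_g$ are 1-Lipschitz and decrease to $r_*$. Since $\nu\ge g$ on $U_g$, we have $\sum_g|U_g|^{1/4}\lesssim_K\|f\|_4$.

A square $Q\ni x$ with $r_{g+1}(x)\le\ell(Q)\le r_g(x)/20$ is unmarked. Indeed, otherwise it would lie in $\mathcal Q_{g+1}$, and then $r_{g+1}(x)\ge9\ell(Q)$. Consecutive unmarked squares containing $x$ determine the same tree.

**Smoothing.** Choose smooth functions $\rho_g$ with $r_g/2\le\rho_g\le2r_g$ and $|D^j\rho_g|\lesssim r_g^{1-j}$ for $j\le3$. We take $\rho_g=r_*$ outside the $r_*$-neighborhood of $U_g$. Let $\zeta\in C_c^\infty(B_1)$ be radial, with integral $1$ and vanishing second moments. Set
$$A_g(x):=\int S(x+\rho_g(x)y)\,\zeta(y)\,dy.$$
Then $D^2A_g(x)$ is the integral of $D^2S$ against a smooth kernel at scale $\rho_g(x)$, and this kernel reproduces constants. Consequently,
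$$|\nabla(A_g-S)|\lesssim K\sigma r_g,\qquad|D^2A_g|\lesssim K\sigma,\qquad|D^3A_g|\lesssim K\sigma/r_g.$$
Put $E_g=A_{g+1}-A_g$. Where $r_{g+1}\le r_g/40$, both kernels see only small squares of a single tree, so $|D^2E_g|\lesssim K\sigma\eta$ there. In the same way, $|D^2A_1|\lesssim K\sigma\eta$ everywhere. The maximal inequality gives $\|D^2A_1\|_4\lesssim\|D^2S\|_4$.

**Steps.** We pass from $0$ to $A_1$ in one step, and from $A_g$ to $A_{g+1}$ in $m$ equal steps. Consider a step $T_{A+E_g/m}T_A^{-1}$ of the second kind.

A given point has midpoints $z$ and $z'$ for the two generating functions, and $|z-z'|\lesssim r_g(z')/m$. If $r_{g+1}(z')\le r_g(z')/80$, then $|D^2E_g|\lesssim K\sigma\eta$ at both midpoints. Otherwise, $|D^3A|\lesssim K\sigma/r_g(z')$ between them. In both cases
$$|D^2(A+E_g/m)(z')-D^2A(z)|\lesssim K\sigma\eta.$$
The step is the identity off a set of area $\lesssim|U_g|$. For small $\eta$, it therefore has size at most $\sigma$ and length $\lesssim\sigma|U_g|^{1/4}$.

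A final step passes from the mollification at scale $r_*$ to $S$. It is negligible as $r_*\to0$. All supports lie in a disk depending only on $K$. Summing the lengths proves the lemma. ∎

### 3.2. Averaging

Next, we show that a $C^1$-small map can be made much smaller in $W^{1,4}$ at a bounded cost.

**Lemma 3.3** (Averaging). *Let $\gamma>0$, and let $\delta$ be sufficiently small in terms of $\gamma$. For each $\phi\in G(B_2)$ with $|\phi|\le\delta$, there are $E_1,E_2\in G(B_8)$ with*
$$|E_j|\lesssim\delta,\qquad\|DE_j-\mathrm{Id}\|_4\le\gamma\delta,\qquad\kappa([\phi]-[E_1]-[E_2])\lesssim_{\gamma,\delta}1.$$

*Proof.* We split $\phi$ approximately into $n$ small factors, and then translate the factors at random.

**One factor.** Let $v$ be a smooth vector field supported in $B_3$, with $|Dv|\le\alpha\le\delta$ and $|\operatorname{div}v|\lesssim\alpha\delta$. We claim that there is a $\psi\in G(B_6)$ with
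$$|\psi|\lesssim\alpha,\qquad\|D\psi-\mathrm{Id}-Dv\|_2\lesssim\alpha\delta.\tag{3.2}$$

Let $\mathcal K$ be the set of $C^{1,1}$ functions supported in $B_5$ with $|D^2S|\le\Lambda\alpha$, where $\Lambda$ is a large absolute constant. It is convex and $C^1$-compact. For $S\in\mathcal K$, put $w_S(z)=v(z-\frac12J\nabla S(z))$. Then $|Dw_S|\le2\alpha$ and $|\operatorname{div}w_S|\lesssim\alpha\delta$.

By Bogovskii's theorem [Bo], there is a field $b\in W_0^{1,2}(B_4)$ with $\operatorname{div}b=\operatorname{div}w_S$ and $\|Db\|_2\lesssim\alpha\delta$. Write $w_S-b=J\nabla S_0$, with $S_0\in W_0^{2,2}(B_4)$.

Second order Lipschitz truncation (cf. [FJM, Appendix]) gives a function $S'$ with $|D^2S'|\le\Lambda\alpha$ that equals $S_0$ off the set $\{\mathcal M(D^2S_0)>8\alpha\}$. This set lies in $B_5$, and
$$\|D^2(S'-S_0)\|_2^2\lesssim\int_{|D^2S_0|>4\alpha}|D^2S_0|^2\lesssim\|Db\|_2^2.$$
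Thus the set of $S'\in\mathcal K$ with $\|D(J\nabla S'-w_S)\|_2\le C\alpha\delta$ is nonempty and convex. As a correspondence in $S$, it has closed graph by weak lower semicontinuity of the norm.

The Kakutani–Fan–Glicksberg theorem gives a fixed point $S$. Since $DT_S=\mathrm{Id}+JD^2S+O(\alpha^2)$, with $D^2S$ evaluated at the midpoint, a mollification of $S$ generates a map satisfying (3.2).

**Roots.** Let $\Phi_0=\mathrm{id}$. Apply the claim successively to $v_i=\frac1n(\phi-\mathrm{id})\circ\Phi_{i-1}^{-1}$ with $\alpha=2\delta/n$, and set $\Phi_i=\psi_i\Phi_{i-1}$. The divergence bound holds because $|\Phi_{i-1}|\lesssim\delta$ and $\operatorname{tr}(D\phi-\mathrm{Id})=-\det(D\phi-\mathrm{Id})$.

By (3.2), $D\Phi_i-D\Phi_{i-1}$ is within $C\delta^2/n$ of $\frac1n(D\phi-\mathrm{Id})$ in $L^2$. So $E_1:=\phi\Phi_n^{-1}$ satisfies $\|DE_1-\mathrm{Id}\|_2\lesssim\delta^2$.

**Translations.** Let $y_1,\dots,y_n$ be independent random vectors with a fixed smooth density $\zeta$ supported in $B_1$. Conjugate $\psi_i$ by the translation by $y_i$, and let $\Psi_i$ be the composition of the first $i$ conjugates. With $A_i=D\psi_i-\mathrm{Id}$, we have
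$$D\Psi_n(x)=\mathrm{Id}+\sum_iA_i(\Psi_{i-1}(x)-y_i)+O(\delta^2).$$
The $i$-th summand is $O(\delta/n)$. Its conditional mean given $y_1,\dots,y_{i-1}$ is $A_i*\zeta(x)+O(\delta^2/n)$. By orthogonality of martingale differences, some outcome $\Psi=\Psi_n$ satisfies
$$\Big\|D\Psi-\mathrm{Id}-\sum_iA_i*\zeta\Big\|_2\lesssim\delta/\sqrt n+\delta^2=:\delta'.$$

The fields $\sum A_i*\zeta$ are bounded in $C^1$, so they range over a precompact subset of $L^2$. Hence there is a finite set of maps $\theta\in G(B_8)$, independent of $\phi$ and with $|\theta|\lesssim\delta$, such that $\|D\Psi-D\theta\|_2\lesssim\delta'$ for one of them. After a tiny perturbation, their Calabi invariants lie in $\mathbb Z[1/2]$, so their costs are finite.

Put $E_2=\Psi\theta^{-1}$. Both $[\Phi_n]$ and $[\Psi]$ equal $\sum[\psi_i]$ up to a cost $\lesssim n$, which gives the cost bound. The $L^4$ bounds follow by interpolation, for $n$ large and $\delta$ small. ∎

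### 3.3. Proof Of Theorem 3.1

We will choose a small $\sigma$ at the end. Let $w_\epsilon$ be the supremum of $\kappa_\epsilon[\Phi]$ over chains in $B_1$ of step size at most $\sigma$ and length at most $4\sigma$. Such products are $C\sigma$-small, so $w_\epsilon\le\pi$ for $\epsilon\ge1$. We show that
$$w_\epsilon\le C+\tfrac12w_{4\epsilon},\tag{3.3}$$
with $C$ independent of $\epsilon$. This bounds $w_\epsilon$ uniformly. The theorem then follows by applying Lemma 3.2 to $\phi$ and cutting the resulting chain into boundedly many pieces.

Consider first a chain in $B_\ell$ of step size at most $K'\sigma$, where $\ell$ is dyadic and $L(K')\ell\le1/2$. Refactor it by Lemma 3.2, cut it into pieces of rescaled length at most $4\sigma$, and use (2.1). Its product then has
$$\kappa_\epsilon\lesssim_{K'}\big(\ell^2+\sigma^{-1}\ell^{3/2}\cdot\text{length}\big)(1+w_{4\epsilon}).\tag{3.4}$$

Now take a chain as in the definition of $w_\epsilon$, and localize it with $\delta=K\sigma$. Morrey's inequality gives
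$$a(x,r)\lesssim\sum_g(\mathcal M|D^2S_g|^3)^{1/3}(z_g(x)).$$
The maps $z_g$ have Jacobian comparable to $1$, so the right side has $L^4$ norm $\lesssim\sigma$. Thus $|\Omega|\lesssim K^{-4}$.

By (2.2), the local chains have step size $\lesssim\sigma$ and length
$$\lesssim\delta\ell_i^{1/2}+\sum_g\|D^2S_g\|_{L^4(B(c_i(g),30\ell_i))}.$$
By (3.4), Hölder's inequality and bounded overlap, their total contribution to $\kappa_\epsilon$ is
$$\lesssim(K|\Omega|+|\Omega|^{3/4})(1+w_{4\epsilon})\lesssim K^{-3}(1+w_{4\epsilon}).$$
Fix $K$ so that this is at most $(1+w_{4\epsilon})/4$.

Next apply Lemma 3.3 to $\Phi^0$, and let $T_S$ be either of the resulting maps. Then $\|S\|_{C^1}\lesssim\gamma\delta$. Take a partition of unity $\chi_j$ on $B_8$ subordinate to disks of radius $\rho/2$, with $\rho$ dyadic, and put $A_j=\sum_{i\le j}\chi_iS$. If $\gamma$ is small in terms of $\rho$, then
$$\|D^2A_j\|_\infty\lesssim\delta,\qquad\|D^2A_j\|_4\lesssim_\rho\gamma\delta,$$
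and $T_{A_{j-1}}^{-1}T_{A_j}$ is supported in a disk of radius $\rho$.

Translate these maps to $B_\rho$ and compose them, at a price $\lesssim_\rho1$. Then (3.4) gives
$$\kappa_\epsilon[T_S]\le C(\rho)+C(K)\big(\rho^2+C(\rho)\gamma\big)(1+w_{4\epsilon}).$$
Choose $\rho$, then $\gamma$, then $\sigma$ sufficiently small. This proves (3.3). ∎

## 4. Cost Bound For Semiconvex Flows

In this section, we prove the main estimate. The *amplitude* of a compactly supported Hamiltonian is the infimum of $\int m(t)\,dt$ over smooth $m>0$ with $D^2H_t\ge-m(t)\mathrm{Id}$. It is invariant under dilation and time reparametrization, and additive under concatenation.

**Theorem 4.1.** *If $H$ is supported in $B_1$ and has amplitude $\Lambda$, then $\kappa[\phi_H]\lesssim1+\Lambda$.*

Theorem 1.4 follows from this and Proposition 2.2. By reversing time, the same bound holds when $-H$ has amplitude $\Lambda$.

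We use three constants, chosen in this order: a large power $A$ of $4$, a small $\delta$, and a large integer $N$. Until §4.4, we assume that $t\in[0,1]$ and that
$$F_t:=H_t+\frac{|x|^2}{2N}\quad\text{is convex.}$$

### 4.1. Laplacian Estimate

The Hessian of a convex function $F$ is bounded by its trace. Moreover, a convex function is controlled in $C^1$ on a disk by its mean absolute value on the doubled disk. Applying the Poincaré inequality twice, we get
$$\operatorname{osc}_{B(x,r)}\nabla F\lesssim r^{-1}\int_{B(x,2r)}\Delta F.\tag{4.1}$$
Since $F_t=|x|^2/2N$ outside $B_1$, we also have $\int_{B_1}\Delta F_t=2\pi/N$, and $|\nabla F_t|\lesssim1/N$ on $B_8$.

**Lemma 4.2** (Bad Set). *The bad set of the flow of $H$ satisfies $|\Omega|\lesssim1/(N\delta)$.*

*Proof.* The function $b(y)=\int|D^2H_t|(\phi^ty)\,dt$ has integral $\lesssim1/N$, since the flow preserves area.

If $x$ is bad, take the largest $r$ with $a(x,r)\ge\delta$. By $(\ast)$, we have $\phi^t(B(x,3r))\supset B(\phi^tx,2r)$. Then (4.1) gives $\delta\lesssim\mathcal Mb(x)+1/N$. The weak type maximal inequality concludes the proof. ∎

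Apply Lemma 2.3. After rescaling by $\ell_i$, the local Hamiltonians take the form
$$K_t=\chi_tf_t+R_t.$$
Here $f_t$ is the rescaled difference between $F_t$ and its affine Taylor polynomial at $\phi^tx_i$, so $f_t$ is convex. We have $\chi_t\ge0$ and $\|\chi_t\|_{C^3}\lesssim1$. Moreover,
$$\|f_t\|_{C^1(B_{100})}+\int_{B_{50}}\Delta f_t+\|R_t\|_{C^3}\le m_t,\qquad\text{where}\qquad\int m_t\,dt\lesssim\delta.$$

**Definition 4.3.** The square $Q_i$ is *thin* if some unit vector $e$ satisfies $\int_0^1\int_{B_{50}}\partial_e^2f_t\le\delta/A^2$.

### 4.2. Rotation Estimate

We now use positivity of rotation to show that most squares are thin.

**Lemma 4.4** (Rotation). *The squares that are not thin have total area $\lesssim_{A,\delta}N^{-2}$.*

*Proof.* Let $Q_i$ be such a square. In the original coordinates, put
$$f_{i,t}(v)=F_t(\phi^tx_i+v)-F_t(\phi^tx_i)-\nabla F_t(\phi^tx_i)\cdot v,\qquad\bar f_i=\int_0^1f_{i,t}\,dt.$$
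These functions are convex and non-negative. Since $x_i$ is good, $\int\sup_{|v|\le r}|\nabla f_{i,t}|\,dt\le2\delta r$ for all $r$.

Let $b_i$ be the mean of $\nabla\bar f_i$ on $B_{2C_1\ell_i}$. For every unit vector $e$, the integral of $\partial_e^2\bar f_i$ over $B_{C_1\ell_i}$ is at least $\delta\ell_i^2/A^2$. Integrating by parts against a cutoff, we find a point of $B_{2C_1\ell_i}$ where
$$\partial_e\bar f_i\ge b_i\cdot e+2c_1\delta\ell_i,\qquad c_1=c_1(A)>0.$$
The function $\bar f_i$ lies above its tangent plane at that point. So for a large $R=R(A)$,
$$\frac{\bar f_i(R\ell_ie)}{R\ell_i}\ge b_i\cdot e+c_1\delta\ell_i\qquad\text{for every unit vector }e.\tag{4.2}$$

Now take two such squares with $|x_i-x_j|\ge2R(\ell_i+\ell_j)$. Let $z(t)=\phi^tx_j-\phi^tx_i$. Let $e(t)$ be its direction and $\vartheta(t)$ the clockwise angle through which it has turned. The equation of motion and convexity give
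$$|z(t)|\Big(\dot\vartheta+\frac1N\Big)=\big\langle\nabla F_t(\phi^tx_j)-\nabla F_t(\phi^tx_i),e(t)\big\rangle\ge\frac{f_{i,t}(R\ell_ie(t))}{R\ell_i}+\frac{f_{j,t}(-R\ell_je(t))}{R\ell_j}\ge0.$$
By $(\ast)$, $|z(t)-z(0)|\le2\delta|z(0)|$. Replacing $e(t)$ by $e=e(0)$ therefore changes the integral of the lower bound by $\lesssim R\delta^2(\ell_i+\ell_j)$.

Put $u(x)=J^{-1}(\exp(J/N)\phi^1(x)-x)$. For small $\delta$, integration and (4.2) yield
$$\langle u(x_j)-u(x_i),e\rangle=|z(1)|\sin\big(\vartheta(1)+\tfrac1N\big)\ge(b_i-b_j)\cdot e+\tfrac12c_1\delta(\ell_i+\ell_j).$$
Thus the open disks of radii $c_1\delta\ell_i/2$ and $c_1\delta\ell_j/2$ about $u(x_i)+b_i$ and $u(x_j)+b_j$ are disjoint. Their centers have norm $\lesssim1/N$. So do their radii, by (4.2) and the bound on $\nabla F_t$.

Finally, choose a Vitali subfamily of the disks $B(x_i,2R\ell_i)$. Comparing areas gives $\sum(c_1\delta\ell_i)^2\lesssim N^{-2}$ over this subfamily. Its five-fold dilates cover all the squares in question. ∎

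### 4.3. Thin Squares

On a thin square, the amplitude can be reduced by a linear change of coordinates.

**Lemma 4.5** (Thin Squares). *Let $K$ be a rescaled local Hamiltonian of a thin square. Up to a cost $\lesssim_A1$, the block $[\phi_K]$ is a signed sum of $\lesssim_A1$ flows on disks of dyadic radius at most $1$, with*
$$\sum(\text{radius})^2\cdot(\text{amplitude})\lesssim\delta/A.$$

*Proof.* Conjugate by the linear map that multiplies $e$ by $A^{-1/2}$ and $Je$ by $A^{1/2}$. The new Laplacian is $A\partial_e^2+A^{-1}\partial_{Je}^2$. So in the new coordinates, $\iint\Delta f_t\lesssim\delta/A$ over the image of $B_{50}$.

Let $\rho=A^{-1/2}/64$, and let $f_t^0$ be a standard mollification of $f_t$ at scale $\rho$. The flow $\Theta^t$ of $\chi_tf_t^0+R_t$ is within $C(A)\delta$ of the identity in $C^2$. By Theorem 3.1, $\kappa[\Theta^1]\lesssim_A1$. The remaining factor of $\phi_K$ is generated by
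$$W_t=\big(\chi_t(f_t-f_t^0)\big)\circ\Theta^t.$$

Cover its support by disks $B(w_j,\rho)$ with bounded overlap, and take a subordinate partition of unity $\xi_j$ at scale $\rho$. Put $\mu_j(t)=\rho^{-2}\int_{B(w_j,32\rho)}\Delta f_t$. On $B(w_j,8\rho)$, convexity and (4.1) give
$$|f_t-f_t^0|\lesssim\mu_j\rho^2,\qquad|\nabla(f_t-f_t^0)|\lesssim\mu_j\rho,\qquad D^2(f_t-f_t^0)\ge-C\mu_j\,\mathrm{Id}.$$
Also $|D^k\chi_t|\lesssim\rho^{-k}$. Hence the product of $W$ with a non-negative cutoff at scale $\rho$, supported in $B(w_j,4\rho)$, has amplitude $\lesssim\int\mu_j\,dt$.

The flows of $W^j=\sum_{i\le j}\xi_iW$ move points by at most $C(A)\delta\ll\rho$. So $\phi_{W^{j-1}}^{-1}\phi_{W^j}$ is unchanged if both Hamiltonians are cut off between radii $3\rho$ and $4\rho$ about $w_j$. These cut-off flows give the required sum, since $\sum_j\rho^2\int\mu_j\,dt\lesssim\delta/A$. ∎

### 4.4. Proof Of Main Estimate

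*Proof of Theorem 4.1.* Let $s_\epsilon$ be the supremum of $\kappa_\epsilon[\phi_H]$ over Hamiltonians on $B_1$ of amplitude less than $1$. These maps are $C$-small, so $s_\epsilon\le\pi$ for large $\epsilon$. As before, it suffices to prove $s_\epsilon\le C+\frac12s_{4\epsilon}$.

Cut the flow into $N$ pieces of amplitude less than $1/N$, and reparametrize each so that §§4.1–4.3 apply. Theorem 3.1 bounds the cost of the maps $\Phi^0$. Apply Lemma 4.5 to the thin squares, and keep the blocks of the other squares, which have amplitude $\lesssim\delta$.

Up to a bounded value of $\kappa_\epsilon$, we obtain a signed sum of flows on disks of bounded total area. The radii $r_j$ are dyadic, with $r_j^2\lesssim1/(N\delta)$. By Lemmas 4.2 and 4.4, the amplitudes $\Lambda_j$ satisfy
$$\sum_jr_j^2\Lambda_j\lesssim N\Big(\frac1{N\delta}\cdot\frac\delta A+\frac{C(A,\delta)}{N^2}\Big)=\frac1A+\frac{C(A,\delta)}N.$$

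Concatenate all flows with the same radius and sign, and cut the results into pieces of amplitude less than $1$. This has bounded price by (R1). The pieces have total area $\lesssim\sum_jr_j^2\Lambda_j+\max_jr_j^2$, which is less than $1/2$ for large $A$ and $N$. Now (2.1) gives the desired inequality. ∎

We will also need the following radial case.

**Corollary 4.6.** *Let $u:[0,\infty)\to[0,\infty)$ be smooth, convex, affine near $0$ and supported in $[0,a]$. Then the time-one map of $u(\pi|y|^2)$ has cost $\lesssim a+u(0)$.*

*Proof.* Apply a dyadic partition of unity to $u''$. This writes $u$ as a finite sum of non-negative convex functions $v_j$, with $v_j''$ supported where the variable is comparable to $4^{-j}\lesssim a$. The Hamiltonian $v_j(\pi|y|^2)$ is supported in a disk of area $\lesssim4^{-j}$. Its amplitude is $\lesssim|v_j'(0)|\lesssim4^jv_j(0)$.

The flows commute. Splitting them off one at a time, largest first, has price $\lesssim\sum4^{-j}\lesssim a$. Now apply Theorem 4.1 and use $\sum v_j(0)=u(0)$. ∎

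## 5. Packings Of Semiconvex Domains

In this section, we convert the commutator bound into packings. The idea of cutting a domain along a factorization into conjugates of a half turn is Edtmair's [E1, §1.5].

### 5.1. Fillings

Let $W$ be a finite disjoint union of star-shaped domains. We say that $W$ *fills* $X$ if the volumes agree and $(1-\epsilon)W$ embeds symplectically in $X$ for all $\epsilon>0$.

**Lemma 5.1** (Adjusting Volumes). *Suppose that $W_0(\lambda)\sqcup\dots\sqcup W_n(\lambda)$ fills $X$ for all $\lambda$ in an open subset of $\mathbb R^n$. Suppose that each $W_j(\lambda)$ is stable and depends continuously on $\lambda$, and that the volumes of $W_1,\dots,W_n$ are local coordinates on the parameter set. Then $X$ is stable.*

*Proof.* By scaling, $p_k(W_j(\lambda))$ is continuous in $\lambda$. By Baire's theorem, the stability thresholds are therefore bounded on some open set of parameters. For each large $k$, this set contains a $\lambda$ for which all the volumes are integer multiples of $\operatorname{vol}(X)/k$. Fill each piece by balls of that volume. ∎

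An *isomorphism* of hypersurfaces is a diffeomorphism preserving the restricted symplectic forms and the directions of the characteristics. We use the Gromov–McDuff theorem as in [E3].

**Lemma 5.2.** *Let $X$ be smooth and star-shaped, and let $X'\subset\mathbb R^4$ be a domain diffeomorphic to a ball. If the boundaries are isomorphic, then $X$ and $X'$ are symplectomorphic.*

*Proof.* The isomorphism extends to collars, so we can glue $X'$ to the complement of $X$. The result is aspherical. Outside a compact subset of $\operatorname{int}X'$, it is identified with the complement of the star-shaped set $(1-\epsilon)X$. By [MS, Theorem 9.4.2], such a manifold is symplectomorphic to $\mathbb R^4$, by a map agreeing with this identification outside any given neighborhood of the compact set. ∎

A hypersurface can be cut along a disk $D$ transverse to its characteristics and *reglued* by $\psi\in G(D)$. Sliding $\psi$ along the characteristics to another transverse disk does not change the isomorphism type.

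Suppose that $X_0=\{s\le0\}$ in a chart $(s,t,y)$ with symplectic form $ds\wedge dt+\omega_{\mathbb R^2}$. For a compactly supported $K(t,y)$, let $X_0(K)$ be the domain given by $\{s\le K\}$ in this chart. Its boundary is $\partial X_0$ reglued by $\phi_K$.

### 5.2. Slicing

For a function $h$ on $[0,P]$ that is positive except at $P$, where it vanishes, put
$$X_h=\{\pi|z_1|^2\le h(\pi|z_2|^2)\}.$$
We call $h$ a *smooth profile* if it is smooth and $h-\mu h'>0$ for $\mu\in[0,P]$. Then $X_h$ is smooth and star-shaped. We call $h$ a *cusp profile* if its extension by zero is smooth, $h'<0$ on $[0,P)$, and $h$ is convex near $P$. We also write $h$ for the Hamiltonian $h(\pi|y|^2)$.

The region between the graphs of two radial Hamiltonians $K_1<K_2$ is symplectomorphic to
$$Z(h)=\{0<t<1,\ 0<s<h\},\qquad h=\int(K_2-K_1)\,dt.$$
Indeed, the evident area-preserving maps of the $(s,t)$-slices become symplectic after a suitable rotation of $y$. By Traynor's construction [T], $(1-\epsilon)X_h$ embeds in $Z(h)$.

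Let $\iota(y)=-y$. For $g\in G(B_{4r})$, put $\tau(g)=\iota g\iota g^{-1}$.

**Lemma 5.3.** *Every commutator in $G(B_r)$ is a product of four elements $\tau(g)$.*

*Proof.* Some conjugate $\iota'$ of $\iota$ by an element of $G(B_{4r})$ displaces $B_r$. Then $[a,b]=[[a,\iota'],b]$ is a product of four conjugates of $\iota$. Finally, $g_1\iota g_1^{-1}\cdot g_2\iota g_2^{-1}=\tau(\iota g_1\iota)\tau(g_2)$. ∎

**Construction 5.4** (Slices). Let $h$ be a profile with $h'=-1/2$ over $B_{4r}$, so that its time-one map equals $\iota$ there. Let $b(t)$ be a bump function of integral $1$, and let $\Theta^t$ be the flow of $-bh$. For $g\in G(B_{4r})$, set
$$K_t=b(t)\,(h\circ g^{-1}-h)\circ(\Theta^t)^{-1}.$$
This Hamiltonian is supported in $B_{4r}$ and generates $\tau(g)$. Straightening the graph of $-bh$ by its flow, and then applying $g^{-1}$, identifies the region $\{-bh<s<K\}$ with $Z(h)$.

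Replacing $h$ by $-h$ gives a second Hamiltonian $K^+$ that generates $\tau(g)$. For this one, $\{K^+<s<bh\}$ is symplectomorphic to $Z(h)$.

Now fix a radial bump function $\beta\ge0$ supported in $B_r$. Call $\psi\in G(B_r)$ *$q$-short* if, for every $\epsilon$, it is a product in $G(B_r)$ of $\phi_{c\beta}$, $q$ commutators and an $\epsilon$-small map. Here $c=\operatorname{Cal}(\psi)/\int\beta$.

Let $b_0,\dots,b_{4q+1}$ be bump functions of integral $1$ with disjoint supports. Let $h_1,\dots,h_{4q}$ be profiles as in Construction 5.4.

**Lemma 5.5** (Slicing). *Let smooth star-shaped domains $X_\nu$ converge to $X$. Suppose that $\partial X_\nu$ is isomorphic to $\partial X_0$, reglued in a chart as above by a $q$-short map with coefficient $c_\nu\to c$. Put*
$$X^\pm=X_0\Big(cb_0\beta\pm\sum_{j=1}^{4q}b_jh_j\Big),$$
*whenever the graph fits in the chart. Then every compact subset of $\operatorname{int}X^-\sqcup\bigsqcup_jZ(h_j)$ embeds in $(1+\epsilon)X$. Likewise, $(1-\epsilon)X\sqcup\bigsqcup_jZ(h_j)$ embeds in any neighborhood of $X^+$. In both cases the volumes agree as $\epsilon\to0$. The same holds with several disjoint charts.*

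*Proof.* Factor the regluing map using Lemma 5.3. Generate $\phi_{c_\nu\beta}$ over the support of $b_0$, and the $\epsilon$-small factor over the support of $b_{4q+1}$. Generate the other factors by Construction 5.4.

By Lemma 5.2, the resulting domain $X_0(K)$ is symplectomorphic to $X_\nu$. It consists of the regions $Z(h_j)$ and a remainder, which converges to $X^-$ as $\nu\to\infty$ and $\epsilon\to0$. Using $K^+$ in place of $K$ gives the second statement. ∎

### 5.3. Cusps

To keep $X^\pm$ smooth, we will use cusp profiles. Theorem 1.1 does not apply to the resulting pieces, so we treat them separately.

**Lemma 5.6.** *If $h$ is a cusp profile, then $X_h$ is stable.*

*Proof.* Exchanging $z_1$ and $z_2$ identifies $X_h$ with $X_w$, where $w=h^{-1}$. The function $w$ is continuous on an interval $[0,P]$. It is smooth with $w'<0$ on $(0,P]$, and convex near $0$.

Let $u$ be the function supported in $[0,a]$ with $u''=\theta w''$, where $\theta$ is a cutoff equal to $1$ near $0$. Then $w_0=w-u$ is a smooth profile. Moreover, $a_1:=a+u(0)$ tends to $0$ with $a$. Cutting off $u''$ near $0$ gives functions $u_\nu\to u$ as in Corollary 4.6.

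Off the set $\{z_1\in\mathbb R_{\ge0}\}$, the domain $X_0=X_{w_0}$ has coordinates $\{-w_0<s\le0,\ 0<t<1\}$. The boundary of $X_{w_0+u_\nu}$ is $\partial X_0$ reglued by $\phi_{u_\nu}$.

Take $\beta$ of height comparable to $a_1$ on a disk of area comparable to $a_1$. By Corollary 4.6, Theorem 4.1 and Proposition 2.2, $\phi_{u_\nu}$ is 2-short in a disk $B_r$ with $r^2\lesssim a_1$, and its coefficient is bounded.

Choose a strictly decreasing smooth profile $k$ on $[0,P]$ with $|k'|\le1/2$, such that $k'=-1/2$ over $B_{4r}$ and $|k'|\lesssim a_1$ outside $B_{8r}$. Put $k_j=k+\lambda_j\chi$ for $j=1,\dots,8$, where $\chi\ge0$ is a radial bump function supported outside $B_{4r}$.

For small $a$ and $\lambda$, the graph defining $X^-$ lies above that of $-w_0$, and $k_0=w_0+c\beta-\sum k_j$ is a smooth profile. In the chart, the interior of $X^-$ is symplectomorphic to $Z(k_0)$. By Lemma 5.5, $X_{k_0}\sqcup\dots\sqcup X_{k_8}$ fills $X_w$. Theorem 1.1(a) and Lemma 5.1 finish the proof. ∎

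### 5.4. Straightening The Boundary

Let $X$ be semiconvex. From now on, constants may depend on $X$. Averaging $H_X$ over rotations near the identity gives smooth domains $X_\nu\to X$. Their defining functions $H_\nu$ are uniformly semiconvex and uniformly Lipschitz near $S^3$.

**Proposition 5.7.** *There are constants $q$ and $r/d$ such that the following holds for all small dyadic $d$. There is a smooth star-shaped $X_0$ with finitely many disjoint charts*
$$\{|s|<1/2,\ 0<t<w,\ |y|<8r\},\qquad w\gtrsim d,$$
*in which $X_0=\{s\le0\}$ and the Liouville form is $(1+s)dt+\lambda_{\mathbb R^2}$. For large $\nu$, $\partial X_\nu$ is isomorphic to $\partial X_0$ reglued in these charts by $q$-short maps in $G(B_r)$. Here $\beta$ is a fixed bump Hamiltonian dilated by $d$, and the coefficients satisfy $|c|\le q$.*

*Proof.* Let $H_0$ be one of the approximations, chosen so that $|H_0-H_\nu|\le d$ on $S^3$ for large $\nu$. Take a partition of unity on $S^3$ at scale $d$. We pass from $H_\nu$ to $H_0$ through the functions $H=\chi H_0+(1-\chi)H_\nu$, where $\chi$ is a partial sum of the partition. These are uniformly Lipschitz and satisfy $D^2H\ge-C/d$. We identify their unit levels $Y_H$ radially.

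For $p\in S^3$, take unitary coordinates $(s+it,y)$ with $p=(1,0)$. Near the ray through $p$, $Y_H$ is a graph $s=f(t,y)$ with
$$|\nabla f|\lesssim1,\qquad D^2f\le C/d.$$
Its characteristics follow the Hamiltonian flow of $f$, so $|dy/dt|\lesssim1$ along them.

**One modification.** Adding one term to $\chi$ changes $f$ to a function $f'$ that differs from it only in a ball $B$ of radius $\lesssim d$. Over any time interval of length $\lesssim d$ near $B$, the maps $\phi_{f'}^{-1}\phi_f$ and $\phi_f\phi_{f'}^{-1}$ are supported in a disk of radius $\lesssim d$, say about $y_0$.

These maps are unchanged if we subtract from $f$ and $f'$ their values at $y_0$ and cut off at a scale comparable to $d$. The negatives of the cut-off Hamiltonians have amplitude $\lesssim1$. By Theorem 4.1 and Proposition 2.2, the maps are 2-short, with bounded coefficient, in a disk of radius $\lesssim d$. We call such maps *elementary*.

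Let $B^+$ be a ball concentric with $B$, of radius $\lesssim d$ but much larger than these disks. Fix $C_2$ so that $C_2d$ is much larger than the diameter of $B^+$.

**Transverse disks.** Let $V(p;a,\rho)=\{|t|\le a,\ |y|\le\rho\}$ in the coordinates at $p$. On regions of size $O(r)$, two such coordinate systems differ by a shift in $t$ and an isometry in $y$, up to an error $O(r^2)$. This error is negligible compared with $d$, since $r/d$ is fixed as $d\to0$.

Choose a maximal disjoint family of boxes $V(q_i;\Lambda d,r/10)$. By volume, each box $V(q_i;2\Lambda d,100r)$ meets at most $N_1$ others, where $N_1$ is independent of $\Lambda$ and $r/d$. Fix $\Lambda=100N_1C_2$.

We can then move the points $q_i$ one at a time along their Hopf circles, by at most $\Lambda d$ in $t$, to points $p_i$ whose slabs $V_i=V(p_i;C_2d,50r)$ are disjoint. Put
$$D_i(\rho)=\{t=0,\ |y|\le\rho\}\subset V_i.$$
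By maximality, every point satisfies $-15\Lambda d\le t\le-5\Lambda d$ and $|y|\le r/3$ in the coordinates of some $p_i$. So, once $r/d$ is large, all characteristics starting in $B^+$ cross a common disk $D_i(r/2)$. They do so inside a ball $\Gamma$ of radius $C_3d$ about $B$, where $C_3$ is independent of $r/d$.

Color the balls $B$ so that the balls $\Gamma$ of each color are disjoint. The number $N_0$ of colors is independent of $r/d$. Now fix $r/d\gg N_0C_3$.

**Moving the modifications.** We perform the modifications color by color. We maintain that $\partial X_\nu$ is isomorphic to $Y_H$ reglued along the disks $D_i(\rho)$. Initially $\rho=r/2$, and $\rho$ increases by $O(C_3d)$ after each color, so it stays below $r$. Consider one ball $B$.

Suppose first that $B^+$ meets some $D_i(\rho)$. Then $B^+\subset V_i$, and we use the coordinates at $p_i$. Let $\phi_-$ and $\phi_+$ be the holonomies of $f$ before and after $t=0$, and define $\phi'_\pm$ from $f'$ in the same way. Replace the regluing map $\psi_i$ by
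$$\big((\phi'_+)^{-1}\phi_+\big)\,\psi_i\,\big(\phi_-(\phi_-')^{-1}\big).$$
This preserves the holonomy across the slab, and both new factors are elementary.

Otherwise, we compensate for the modification by an elementary regluing along a disk $\Delta\subset B^+$ just after $B$. The disks $D_i(\rho)$ that meet $\Gamma$ lie in disjoint slabs which cut across $\Gamma$. All characteristics from $\Delta$ cross these slabs in the same order.

Take the first $i$ in this order for which some characteristic from $\Delta$ hits $D_i(\rho)$. Then $\Delta$ slides into $D_i(\rho+O(C_3d))$ within $\Gamma$, without meeting any other regluing. So $\psi_i$ is multiplied by a conjugate of an elementary map.

At the end $H=H_0$, and each $\psi_i$ is a product of boundedly many conjugates of elementary maps. A conjugate of $\phi_{c\beta}$ differs from $\phi_{c\beta}$ by a commutator. Thus $\psi_i$ is $q$-short, with $q$ independent of $d$ and $\nu$.

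**Charts.** The Liouville form restricts to $\lambda_{\mathbb R^2}$ on $D_i(16r)$. Flow this disk by the Reeb flow for a time $w\gtrsim d$, staying inside $V_i$. On the cone over the resulting flow box, use as coordinates $s=H_0-1$, the Reeb time and $\sqrt{H_0}\,y$. These are the required charts. ∎

### 5.5. Proof Of Main Theorems

*Proof of Theorem 1.2.* Apply Proposition 5.7, and pass to a subsequence along which the coefficients converge. Let $h$ be the dilation by $r$ of a fixed cusp profile, chosen so that $h$ is supported in $B_{7r}$ and $h'=-1/2$ over $B_{4r}$.

In each chart use the profiles $h_j=h+\lambda_j\chi$. Here $\chi\ge0$ is a radial bump function supported between radii $5r$ and $6r$, and the parameters $\lambda_j$ are small and independent.

The Hamiltonians $K$ defining $X^\pm$ are smooth and satisfy
$$|K|+|y\cdot\nabla K|\lesssim r^2/d\lesssim d.$$
So for small $d$, they fit in the charts and $X^\pm$ are smooth star-shaped domains. By Lemma 5.5,
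$$X^-\sqcup\bigsqcup_jX_{h_j}\ \text{ fills }X,\qquad\text{and}\qquad X\sqcup\bigsqcup_jX_{h_j}\ \text{ fills }X^+.\tag{5.1}$$
The domain $X^-$ is stable by Theorem 1.1(a), and the domains $X_{h_j}$ are stable by Lemma 5.6. Their volumes vary independently with the $\lambda_j$. By Lemma 5.1, $X$ is stable. ∎

*Proof of Theorem 1.3.* We argue as in [H2, E1]. ECH capacities are monotone and conformal, and they satisfy $c_{j+k}(W\sqcup W')\ge c_j(W)+c_k(W')$ [H1]. Thus if $W\sqcup W'$ fills $Y$, then
$$e_{j+k}(Y)\ge e_j(W)+e_k(W')-O(1)\qquad\text{whenever}\qquad k=j\cdot\frac{\operatorname{vol}(W')}{\operatorname{vol}(W)}+O(1).\tag{5.2}$$
The error term of a ball is bounded. By (5.2), the error term of any finite disjoint union of stable domains is bounded below. This applies to $X$ and to $\bigsqcup_jX_{h_j}$.

Now apply (5.2) to the second filling in (5.1). Since $e_k(X^+)$ is bounded by Theorem 1.1(b), $e_k(X)$ is bounded above. ∎
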